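\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{ex}[subsection]{Example}
\newtheorem{rmk}[subsection]{Remark}

\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\tqed}{\hfill$\triangleleft$}

\begin{document}

\title{Exotic spheres in almost every dimension via the norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use multiplicative norms to show that periodicity in stable homotopy theory sets in at a linear rate. It follows that divided Greek letter elements survive in a range that is optimal up to constant factors, at every prime and height. These elements fill almost every stem: for each prime $p$, the cokernel of $J$ has $p$-torsion in all but $O(X/\log X)$ of the first $X$ stems. In particular, exotic spheres exist in a set of dimensions of density one.
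\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Kervaire and Milnor \cite{KM} showed that for $d\geq5$ the group $\Theta_d$ of homotopy $d$-spheres maps to $\coker J_d=\pi_d\bbS/\operatorname{im}J$, with kernel the spheres that bound parallelizable manifolds and with cokernel of order at most two. Deciding which spheres carry exotic smooth structures is therefore largely a matter of deciding which stable stems contain more than the image of $J$.

In odd dimensions the answer is known: the smooth structure is unique only in dimensions $1$, $3$, $5$ and $61$ \cite{WX}. In even dimensions the known examples come from particular periodic families. These account for more than half of the even dimensions \cite{BHHM}, and further congruence classes have since been added, for example in \cite{BBQ}. To our knowledge a positive proportion of dimensions has remained open. Our main result is the following.

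\begin{theorem}[\ref{thm:density}]\label{intro:density}
Fix a prime $p$ and a number $A>0$. For all but $O(X/\log X)$ of the integers $d\leq X$, the $p$-primary part of $\coker J_d$ has rank greater than $(\log d)^A$.
\tqed
\end{theorem}

\begin{cor}
For all but $O(X/\log X)$ of the dimensions $d\leq X$, there is an exotic $d$-sphere that does not bound a parallelizable manifold.
\qed
\end{cor}

The periodicity theorem \cite{HS} supplies infinitely many periodic families, but it gives too little control over their periods to fill the stems. The usual way to extend a periodic element over a thicker complex is to take powers and apply the Leibniz rule. This doubles the thickness at the cost of multiplying the period by at least $p$. In algebra, the Frobenius multiplies both by $p$. The difference matters: with the algebraic rate, each scale $p^N$ covers a fixed proportion of all degrees, while with any smaller exponential rate these proportions form a convergent series.

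We obtain the algebraic rate from the norm $x\mapsto x^{\otimes n}$. Our starting point is Balderrama's proof of the Kahn--Priddy theorem \cite{Bal}. There the norm differs from an additive operation by a transfer, and the argument passes to smashing localizations because the norm preserves their units. We use the same two features in the opposite way. Working modulo $p^2$, we make the transfer terms vanish coherently, and what is left is a Frobenius. It applies to smashing localizations, and hence to negative powers of $v_h$.

\subsection{A linear periodicity theorem}

Let $F$ be a finite $p$-local spectrum. A spectrum has \emph{$F$-level at most $k$} if it can be built in $k$ steps from spectra of the form $F\otimes Z$, allowing retracts (Definition \ref{def:level}).

\begin{theorem}[\ref{thm:periodicity}]\label{intro:periodicity}
Let $F$ have type $h\geq1$. There is an integer $c\geq1$ such that every spectrum $M$ of $F$-level at most $p^N$ with $p^2\cdot\mathrm{id}_M=0$ has a self-map inducing multiplication by $v_h^{cp^N}$ on $BP_*M$.
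\tqed
\end{theorem}

\begin{ex}
For odd $p$, the Moore spectrum $\bbS/(p,v_1^j)$ has a $v_2^t$-self map with $t=O(j)$. This is sharp up to the constant, since $v_2^t$ is invariant modulo $(p,v_1^j)$ only if $t\geq j$.
\tqed
\end{ex}

\subsection{A realization theorem for Greek letter elements}

An invariant element of $BP_*/(p^\infty,\dots,v_{h-1}^\infty)$ determines, by $h$ connecting homomorphisms, a \emph{Greek letter element} on the $h$-line of the Adams--Novikov $E_2$-term \cite{MRW}.

\begin{theorem}[\ref{thm:greek}]\label{intro:greek}
For each prime $p$ there are positive integers $c_1,c_2,\dots$ with the following property. Let $j_0=1$ and let $j_1,\dots,j_h$ be positive integers. Suppose that for each $i\geq1$ there is an $N_i\geq0$ with
\begin{equation}\label{eq:admissible}
p^{N_i}\geq j_{i-1}\qquad\text{and}\qquad c_ip^{N_i}\mid j_i .
\end{equation}
Then the Greek letter element of $v_h^{j_h}/(p\,v_1^{j_1}\cdots v_{h-1}^{j_{h-1}})$ is a permanent cycle.
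\tqed
\end{theorem}

With all $c_i=1$, condition \eqref{eq:admissible} is the usual one for the ideal $(p,v_1^{j_1},\dots,v_h^{j_h})$ to be invariant. The closest earlier results we know concern $h=2$ and $p\geq5$. Oka \cite{Oka} realized $\beta_{tp^N/j}$ for $t\geq2$, $N\geq 3$ and $j\leq2^{N-2}p$. Sharper bounds in that case are stated by J.~Lin \cite{Lin}; we do not use them.

\subsection{The density theorem}

A typical stem $d\equiv-h$, modulo a fixed integer, contains on the order of $(\log d)^{h-1}$ of the monomials in Theorem \ref{intro:greek}. It is hard to decide whether a given Greek letter element is nonzero, so we count instead. Every relation among these elements comes from a lower line of the $E_2$-term, and we show that those lines have average rank $O((\log d)^{h-2})$. This gives Theorem \ref{intro:density}. In particular it gives an explicit family of unbounded average rank, as asked for in \cite{Bur}, although our concern is with individual stems.

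\begin{rmk}
We do not prove that \emph{every} sufficiently large dimension has an exotic sphere. Our families miss, for example, stems $d$ for which $d+h$ is divisible by a very large factorial. We also do not compute the constants $c$ and $c_i$.
\tqed
\end{rmk}

\begin{rmk}
Several ingredients are borrowed. The use of $\Omega^2S^{b+1}$ and the $p$-power stages of the James filtration in Proposition \ref{prop:universal} goes back to Toda \cite{Toda}, and is central to the proof of the nilpotence theorem \cite{DHS}. The loss of one filtration per cell in Lemma \ref{lem:retraction} is the mechanism behind Steenrod operations in Adams spectral sequences \cite[Chapter IV]{BMMS}. Levels and the ghost lemma are as in \cite{Chr}. Section \ref{sec:ext} uses descent along Frobenius kernels, as in \cite{CPSK}.
\tqed
\end{rmk}

\subsection*{Conventions}

From now on we fix a prime $p$ and localize all spectra at $p$. Group actions are Borel actions. We regard $v_i$ as an element of $\pi_*MU$ through the split ring map $BP\to MU$, and write $H^{s,t}(M)=\Ext^{s,t}_{BP_*BP}(BP_*,M)$. The rank of a finite abelian $p$-group is its minimal number of generators. We use the thick subcategory and periodicity theorems of \cite{HS}, and the finite localizations $L_i^f$ of \cite{Mil}.

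\section{The Frobenius}

\subsection{Preliminaries}

Let $F$ be a finite spectrum and let $V=F\otimes DF$, a ring spectrum. Write $\iota\colon I\to\bbS$ for the fiber of its unit, and set
\[
I^k=I^{\otimes k},\qquad A_k=\bbS/I^k\otimes\bbS/p^2 .
\]
The \emph{length} of a finite filtration is its number of layers. Filtrations of lengths $k$ and $l$ tensor to one of length $k+l-1$.

\begin{defn}\label{def:level}
A spectrum has \emph{$F$-level at most $k$} if it is a retract of a spectrum with a filtration of length $k$ whose layers are retracts of spectra $V\otimes Z$. A map has $F$-level at most $k$ if it factors through such a spectrum.
\tqed
\end{defn}

Level is subadditive in cofiber sequences and does not increase under tensoring. If $F$ has type $h$, then every finite spectrum of type at least $h$ has finite level, by the thick subcategory theorem. The spectrum $\bbS/I^k$ is filtered by the layers $V\otimes I^j$ with $j<k$.

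\begin{lemma}\label{lem:extend}
If $M$ has level at most $k$, then $\iota^{\otimes k}\otimes M$ is null. Any class in $\pi_d(Z\otimes\bbS/p^2)$ of level at most $k$ extends over $\Sigma^dA_k$.
\end{lemma}
\begin{proof}
The map $\iota\otimes V$ is null, and the first claim follows by induction on $k$. So a class of level at most $k$ extends over $\Sigma^d\bbS/I^k$. It extends over $\Sigma^dA_k$ because $p^2$ acts as zero on $\bbS/p^2$.
\end{proof}

A \emph{filtered spectrum} is a tower $Z=(\cdots\to Z^1\to Z^0)$, and we tensor these by Day convolution. Write $S^d(k)$ for the tower that is $S^d$ in filtrations at most $k$ and zero above.

\subsection{The universal example}

Fix an even integer $b$, and let
\[
C=\operatorname{cofib}\bigl(S^{b-1}(0)\to S^{b-1}(1)\bigr).
\]
Then $C^0=0$, and the layers of $C$ are $\gr^0C=S^b$ and $\gr^1C=S^{b-1}$. Fix $N\geq0$, and set
\[
m=p^N,\qquad n=p^2m,\qquad W=(C^{\otimes n})^0/(C^{\otimes n})^{m+1}.
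\]
The $\Sigma_n$-spectrum $W$ is $(bn-m)$-connective and projects onto $(S^b)^{\otimes n}$.

\begin{prop}\label{prop:universal}
The bottom class of $(S^b)^{\otimes n}_{\h\Sigma_n}\otimes\bbS/p^2$ lifts to $\pi_{bn}(W_{\h\Sigma_n}\otimes\bbS/p^2)$.
\end{prop}
\begin{proof}
Work with filtered spectra carrying an additional grading by weight, and give $S^{b-1}$ weight one. Let $\Lambda(k)$ be the free $\bbE_2$-algebra on $S^{b-1}(k)$, and form the $\bbE_1$-algebra
\[
U=\Lambda(1)\otimes_{\Lambda(0)}\bbS .
\]
The same formula with free $\bbE_\infty$-algebras gives the free $\bbE_\infty$-algebra on $C$. So there is a map of algebras $U\to\bigoplus_w(C^{\otimes w})_{\h\Sigma_w}$. We shall show that the weight $n$ part of $U^0/U^{m+1}$ has only two cells.

We have $U^0=\bbS$, in weight zero. On associated graded objects, the map $\Lambda(0)\to\Lambda(1)$ factors through the augmentation. Hence
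\[
\gr U\simeq\Lambda\otimes(\bbS\otimes_\Lambda\bbS)
\]
as algebras, where $\Lambda$ is the free $\bbE_2$-algebra on $S^{b-1}$. The second factor is the free $\bbE_1$-algebra on a class $x$ of degree $b$, weight one and filtration zero. By \cite[Part III]{CLM},
\[
H_*(\gr U;\bbF_p)=\bbF_p[x]\otimes E[x_0,x_1,\dots]\otimes\bbF_p[y_1,y_2,\dots].
\]
Here $x_j$ and $y_j$ have weight and filtration $p^j$, and degrees $bp^j-1$ and $bp^j-2$. When $p=2$, the relation $x_j^2=0$ is replaced by $x_j^2=y_{j+1}$. For $b>0$ these are the homologies of $\Omega S^{b+1}$ and $\Omega^2S^{b+1}$; changing $b$ by $2$ only shifts the weight $w$ part by $2w$.

Consider the multiplicative spectral sequence with this $E_1$-term, converging to $H_*(U^0;\bbF_p)=\bbF_p$. The $x_j$ and $y_j$ come from $\Lambda(1)$, so they are permanent cycles. Let $B_j$ be the subalgebra generated by the $x_i$ and $y_i$ with $i>j$, and put $z_j=x^{p^j(p-1)}x_j$. We claim that
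\[
E_{p^j}=\bbF_p[x^{p^j}]\otimes E[x_j]\otimes B_j,
\]
and that, up to units,
\[
d_{p^j}(x^{p^j})=x_j,\qquad d_{p^j(p-1)}(z_j)=y_{j+1}.
\]
Assume the formula for $E_{p^j}$. In weight $p^j$ the only classes are $x^{p^j}$ and $x_j$, which forces the first differential. For $p=2$ the second follows by the Leibniz rule. For odd $p$ the next page is $\bbF_p[x^{p^{j+1}}]\otimes E[z_j]\otimes B_j$. In weight $p^{j+1}$ it has basis $x^{p^{j+1}},z_j,x_{j+1},y_{j+1}$, and the only possible cancellation is $z_j\mapsto y_{j+1}$ and $x^{p^{j+1}}\mapsto x_{j+1}$. In both cases we obtain the formula for $E_{p^{j+1}}$.

The sources of differentials thus have the following basis, where $\mu$ runs over the monomials of $B_j$:
\begin{enumerate}
\item $x^{kp^j}\mu$ with $p\nmid k$, supporting a differential of length $p^j$;
\item $x^{kp^{j+1}}z_j\mu$, supporting a differential of length $p^j(p-1)$.
\end{enumerate}
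The weight and filtration of $\mu$ are multiples of $p^{j+1}$.

In positive weight, the homology of $U^0/U^{m+1}$ has a basis indexed by the differentials whose source has filtration at most $m$ and whose target does not. Consider a weight $w>0$ divisible by $pm$. A source of type (1) has $p^j$ exactly dividing $w$, so $j>N$. Its filtration is at most $m$ only if $\mu=1$, which gives the class $x^w$. A differential of type (2) runs from filtration $lp^{j+1}+p^j$ to filtration $(l+1)p^{j+1}$ for some $l\geq0$. It crosses $m$ only if $j=N$ and $l=0$, which gives the class $x^{w-m}x_N$.

So in weight $w$ the finite spectrum $U^0/U^{m+1}$ has one cell in each of the dimensions $bw-1$ and $bw$, and its projection to $\gr^0U$ is the pinch map up to a unit. Let $\alpha$ be the top homology class in weight $pm$. Its Bockstein $\beta\alpha$ comes from $\gr^mU$. There $\alpha$ acts through the central element $x^{pm}$, so $\alpha$ commutes with $\beta\alpha$, and $\beta(\alpha^p)=0$. Since $\alpha^p$ is the top class in weight $n$, the attaching map in weight $n$ has degree divisible by $p^2$.

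Therefore $x^n$ lifts to $\pi_{bn}(U^0/U^{m+1}\otimes\bbS/p^2)$. Its image in $W_{\h\Sigma_n}\otimes\bbS/p^2$ is the required class.
\end{proof}

Let $E$ be the $m$-skeleton of a free contractible $\Sigma_n$-complex with finite skeleta. For a $\Sigma_n$-spectrum $Z$, abbreviate
\[
D(Z)=(E_+\otimes Z)_{\h\Sigma_n}.
\]
The cofiber of $D(W)\to W_{\h\Sigma_n}$ is $(bn+1)$-connective. So the class of Proposition \ref{prop:universal} lifts to a class
\[
\kappa\in\pi_{bn}(D(W)\otimes\bbS/p^2).
\]
Since $m\geq1$, the image of $\kappa$ in $D((S^b)^{\otimes n})\otimes\bbS/p^2$ is again the bottom class.

\subsection{The construction}

Let $R$ be the tower $\cdots\to I^2\to I\to\bbS$. Let $T=R^{\otimes n}$, with its $\Sigma_n$-action, so that $T^0=\bbS$.

\begin{lemma}\label{lem:retraction}
The composite $D(T^0)\to\bbS\to\bbS/I^m$ extends to a map
\[
\rho\colon D(T^0/T^{2m+2})\to\bbS/I^m .
\]
\end{lemma}
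\begin{proof}
The tower $V\otimes R$ has null transition maps, so it is a sum of towers each concentrated in one filtration. A Day convolution of such towers again has null transition maps. Applying this to one factor of $T$ at a time, we see that each $T^{s+1}\to T^s$ becomes nonequivariantly null after tensoring with $V$. Hence every equivariant map from $T^s$ to a spectrum coinduced from some $V\otimes Z$ vanishes on $T^{s+1}$.

The $\Sigma_n$-spectrum $DE_+\otimes\bbS/I^m$, where $DE_+$ is the dual of $E_+$, has a filtration of length $2m$ whose layers are coinduced from spectra of this form. So every equivariant map from $T^0$ to it vanishes on $T^{2m}$, and a fortiori on $T^{2m+2}$. The lemma follows by adjunction.
\end{proof}

\begin{theorem}\label{thm:frobenius}
Let $L$ be the unit of a smashing localization, and let $\xi\in\pi_b(L\otimes\bbS/I^2)$ with $b$ even. For $m=p^N$ and $n=p^2m$ there is a class
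\[
\Phi\xi\in\pi_{bn}(L\otimes A_m)
\]
with the following properties.
\begin{enumerate}
\item Let $K$ be an $\bbE_\infty$-$L$-algebra. If the image of $\xi$ in $K_b(\bbS/I^2)$ is $\lambda\cdot1$ for some $\lambda\in\pi_bK$, then the image of $\Phi\xi$ in $K_{bn}(A_m)$ is $\lambda^n\cdot1$.
\item Let $F'$ be another finite spectrum. If the image of $\xi$ in $(L/\bbS)\otimes\bbS/I^2$ has $F'$-level at most $k$, then the image of $\Phi\xi$ in $(L/\bbS)\otimes A_m$ has $F'$-level at most $nk+m$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $C_2$ be the cofiber of $S^{b-1}(0)\to S^{b-1}(2)$, that is, $C$ with its filtration doubled. Maps $C_2\to Z$ of filtered spectra are the same as maps $S^b\to Z^0/Z^2$. So $\xi$ is a map $C_2\to L\otimes R$. Taking $n$th tensor powers and multiplying in $L$ gives an equivariant map $C_2^{\otimes n}\to L\otimes T$. Dividing by filtration $2m+2$ gives
\[
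\Psi\colon W\to L\otimes T^0/T^{2m+2}.
\]
Define $\Phi\xi$ to be the image of $\kappa$ under $\rho\circ D(\Psi)$.

(1) By hypothesis, $C_2\to K\otimes R$ factors as $C_2\to S^b(0)\xrightarrow{\lambda}K\otimes R$. So after mapping to $K$, the map $\Psi$ factors equivariantly as
\[
W\to(S^b)^{\otimes n}\xrightarrow{\lambda^{\otimes n}}K\otimes T^0\to K\otimes T^0/T^{2m+2}.
\]
The first map sends $\kappa$ to the bottom class, and $\rho$ restricts to the augmentation on $D(T^0)$. The image of $\kappa$ is therefore $\lambda^n\cdot1$.

(2) Write $V'$ and $I'$ for the spectra associated to $F'$, and $g\colon(I')^k\to\bbS$ for the canonical map. By Lemma \ref{lem:extend}, the composite
\[
(I')^k\otimes C_2\to C_2\to L\otimes R
\]
vanishes in $(L/\bbS)\otimes R$, so it lifts to $R$. Take $n$th tensor powers of this lift. We find that the composite
\[
\overline\Psi\colon W\to(L/\bbS)\otimes T^0/T^{2m+2}
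\]
is equivariantly annihilated by $g^{\otimes n}$, where $\Sigma_n$ permutes the factors. So $\overline\Psi$ factors through $Q\otimes W$, where $Q$ is the cofiber of $g^{\otimes n}$.

The $n$th Day power of the finite tower $(I')^k\to\cdots\to I'\to\bbS$ gives $Q$ an equivariant filtration of length $nk$. Each layer is nonequivariantly a sum of tensor products with at least one factor $V'$. Combine this with the skeletal filtration of $E_+$, which has length $m+1$ and free layers. It follows that $D(Q\otimes W)$ has $F'$-level at most $nk+m$. The image of $\Phi\xi$ factors through $D(Q\otimes W)\otimes\bbS/p^2$.
\end{proof}

\section{The periodicity and realization theorems}

We first record the standard input to which the Frobenius will be applied.

\begin{lemma}\label{lem:moore}
Let $Z$ be finite of type at least $h\geq1$. Any map $\bbS\to Z$ factors through the bottom cell of a finite spectrum $M$ with
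\[
BP_*M=BP_*/(p^{a_0},v_1^{a_1},\dots,v_{h-1}^{a_{h-1}}).
\]
Moreover $M$ has a $v_h$-self map inducing multiplication by a power of $v_h$.
\end{lemma}
\begin{proof}
For any such $M$, a $v_h$-self map exists by the periodicity theorem. It induces multiplication by an invariant element, which is a unit times a power of $v_h$ modulo $(p,\dots,v_{h-1})$. That ideal is nilpotent in $BP_*M$ and contains $p$. So for large $k$ the $(p-1)p^k$th iterate induces a power of $v_h$.

Now construct $M$ by induction, starting from $\bbS$ and the self-map $p$. Suppose that the map factors through $M'$ of type $i<h$, with $v_i$-self map $f$. Then $f$ acts nilpotently on $DM'\otimes Z$, which has type greater than $i$. So the map factors through $M'/f^k$ for large $k$.
\end{proof}

\begin{theorem}\label{thm:periodicity}
Let $F$ have type $h\geq1$. There is an integer $c\geq1$ such that every spectrum $M$ of $F$-level at most $p^N$ with $p^2\cdot\mathrm{id}_M=0$ has a self-map inducing multiplication by $v_h^{cp^N}$ on $BP_*M$.
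\end{theorem}
\begin{proof}
By Lemma \ref{lem:moore} there is a class $\xi\in\pi_*(\bbS/I^2)$ with Hurewicz image $v_h^e\cdot1$, for some $e\geq1$. Apply Theorem \ref{thm:frobenius} with $L=\bbS$, $K=MU$ and $m=p^N$. The hypotheses on $M$ give a retraction $M\otimes A_m\to M$ of the unit. Composing it with $M\otimes\Phi\xi$ gives a self-map inducing $v_h^{ep^{N+2}}$ on $MU_*M$, and hence on its summand $BP_*M$.
\end{proof}

Define spectra $\mathcal N_i$ by $\mathcal N_0=\bbS$ and the cofiber sequences
\[
\mathcal N_i\to L_i^f\mathcal N_i\to\mathcal N_{i+1}.
\]
In $BP$-homology these give the short exact sequences of the chromatic resolution, with $BP_*\mathcal N_i=BP_*/(p^\infty,\dots,v_{i-1}^\infty)$. Let
\[
\delta\colon H^{0,u}(BP_*\mathcal N_h)\to H^{h,u}(BP_*)
\]
be the iterated connecting homomorphism. If $z$ is the Hurewicz image of a class in $\pi_u\mathcal N_h$, then $\delta z$ is a permanent cycle, by the geometric boundary theorem \cite[Theorem 2.3.4]{Rav}. So Theorem \ref{intro:greek} follows from the next statement.

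\begin{theorem}\label{thm:greek}
There are positive integers $c_1,c_2,\dots$ such that, whenever $j_1,\dots,j_h$ satisfy \eqref{eq:admissible}, the monomial
\[
v_h^{j_h}/(p\,v_1^{j_1}\cdots v_{h-1}^{j_{h-1}})
\]
is the Hurewicz image of a class in $\pi_*\mathcal N_h$.
\end{theorem}
\begin{proof}
For each $i\geq1$ fix a finite spectrum $F_i$ of type $i$, with associated spectra $I_i$ and $A_{i,k}$. Use Lemma \ref{lem:moore} to factor $\bbS\to\bbS/I_i^2$ through a spectrum $M_i$ with a self-map $f_i$ inducing $v_i^{e_i}$. Let $l_i\geq1$ bound the $F_{i+1}$-level of $M_i/f_i$. Write $L_i=L_i^f\bbS$, so that $L_i\otimes M_i=f_i^{-1}M_i$.

For $t\geq1$, applying $f_i^{t}$ and $f_i^{-t}$ to the bottom cell gives classes
\[
\xi_{i,t}\in\pi_*(\bbS/I_i^2),\qquad\xi_{i,-t}\in\pi_*(L_i\otimes\bbS/I_i^2),
\]
with Hurewicz images $v_i^{\pm te_i}\cdot1$. The image of $\xi_{i,-t}$ in $(L_i/\bbS)\otimes\bbS/I_i^2$ factors through a suspension of $M_i/f_i^t$. It therefore has $F_{i+1}$-level at most $tl_i$.

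Say that $z\in\pi_d\mathcal N_i$ has \emph{depth at most $k$} if it extends over $\Sigma^dA_{i,k}$. The class $z_1=1/p\in\pi_0\mathcal N_1$ factors through $\bbS/p^2$, so by Lemma \ref{lem:extend} it has depth at most some constant $D_1$. Put $D_{i+1}=2l_i$, choose $k_i\geq0$ with $p^{k_i}\geq D_i$, and define
\[
c_i=e_ip^{k_i+2}.
\]

We construct, for $1\leq i\leq h$, a class $z_i\in\pi_*\mathcal N_i$ with Hurewicz image $1/(p\,v_1^{j_1}\cdots v_{i-1}^{j_{i-1}})$ and depth at most $D_ij_{i-1}$. Given $z_i$, set $m=p^{N_i+k_i}$ and $n=p^2m$. By \eqref{eq:admissible} we have $m\geq D_ij_{i-1}$, and $j_i=te_in$ for some $t\geq1$. So $z_i$ extends to a map $\tilde z_i$ from a suspension of $A_{i,m}$ to $\mathcal N_i$.

Suppose $i<h$. Define $z_{i+1}$ to be the image of $\Phi\xi_{i,-t}$ under
\[
L_i\otimes A_{i,m}\to(L_i/\bbS)\otimes A_{i,m}\xrightarrow{\ \tilde z_i\ }(L_i/\bbS)\otimes\mathcal N_i=\mathcal N_{i+1},
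\]
where we suppress suspensions. The $\bbE_\infty$-ring $K=v_i^{-1}MU$ annihilates finite spectra of type $i+1$, so it is an $L_i$-algebra. Also $MU\otimes L_i\otimes A_{i,m}\simeq K\otimes A_{i,m}$, since $A_{i,m}$ is finite of type at least $i$. By Theorem \ref{thm:frobenius}(1), the Hurewicz image of $z_{i+1}$ is $v_i^{-j_i}$ times that of $z_i$.

By Theorem \ref{thm:frobenius}(2), the image of $\Phi\xi_{i,-t}$ in $(L_i/\bbS)\otimes A_{i,m}$ has $F_{i+1}$-level at most
\[
ntl_i+m\leq D_{i+1}j_i .
\]
This target has the form $Z\otimes\bbS/p^2$, so Lemma \ref{lem:extend} gives the required bound on the depth of $z_{i+1}$.

Finally, for $i=h$, the class $\tilde z_h\circ\Phi\xi_{h,t}$ has the stated Hurewicz image, by Theorem \ref{thm:frobenius}(1) with $L=\bbS$ and $K=MU$.
\end{proof}

\section{The size of the lower lines}\label{sec:ext}

The goal of this section is the following estimate.

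\begin{prop}\label{prop:ext}
For each $s\geq0$,
\[
\sum_{t\leq X}\dim H^{s,t}(BP_*/p)=O(X\log^sX).
\]
\end{prop}

Let $G$ be the affine group scheme with coordinate ring $BP_*BP/(p,v_1,\dots)=\bbF_p[t_1,t_2,\dots]$. It acts on $Q=\bbF_p[v_0,v_1,\dots]$ by
\[
v_k\mapsto\sum_{i=0}^kv_i\,t_{k-i}^{p^i},\qquad t_0=1 .
\]
Here $|v_k|=|t_k|=2(p^k-1)$. The algebraic Novikov spectral sequence \cite[Section 4.4]{Rav} gives
\[
\dim H^{s,t}(BP_*/p)\leq\dim H^{s,t}(G;Q/v_0).
\]
Write $a_s(X)$ for the dimension of $H^s(G;Q/v_0)$ in degrees at most $X$. For $s\geq1$, write $b_s(X)$ for the corresponding dimension of $H^s(G;Q)$. We have $H^0(G;Q)=\bbF_p[v_0]$ and $H^0(G;Q/v_0)=\bbF_p[v_1]$, and we set $b_0(X)=X+1$.

Let $G_1$ be the kernel of the Frobenius of $G$. It is a product of copies of $\alpha_p$, one for each $t_k$. The quotient $G/G_1$ is a copy of $G$ with degrees multiplied by $p$.

\begin{lemma}\label{lem:a}
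For $X\geq2$ we have $a_s(X)=O\bigl(\sum_{i=0}^s(\log X)^i\,b_{s-i}(X)\bigr)$.
\end{lemma}
\begin{proof}
The group $G_1$ acts trivially on $Q/v_0$. The substitution $v_k\mapsto v_{k+1}$, $t_k\mapsto t_k^p$ identifies the action of $G$ on $Q$ with that of $G/G_1$ on $Q/v_0$, and it does not decrease degrees. So $H^j(G/G_1;Q/v_0)$ has dimension at most $b_j(X)$ in degrees at most $X$.

Only $O(\log X)$ of the factors of $G_1$ contribute in this range, so $H^i(G_1;\bbF_p)$ has dimension $O(\log^iX)$ there. Filter it by degree, with trivial $G/G_1$-modules as layers, and apply the Hochschild--Serre spectral sequence.
\end{proof}

Let $\phi$ be the endomorphism of $H^s(G;Q)$ induced by the $p$th power map. It multiplies degrees by $p$ and satisfies $\phi(v_0y)=v_0^p\phi(y)$.

\begin{lemma}\label{lem:frob}
Let $s\geq1$ and $H=H^s(G;Q)$. For every $k\geq0$,
\[
v_0^{s(p^k-1)}H\subset\bbF_p[v_0]\cdot\phi^k(H).
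\]
\end{lemma}
\begin{proof}
It suffices to treat $k=1$ and iterate. The $i$th factor $\alpha_p$ of $G_1$ acts on $Q$ through the derivation $\partial=v_0\,\partial/\partial v_i$. Its cohomology with coefficients in $\bbF_p[v_0,v_i]$ is computed by the complex with differentials alternately $\partial$ and $\partial^{p-1}$. The result is $\bbF_p[v_0,v_i^p]$ in cohomological degree zero, and is killed by $v_0^{p-1}$ in positive cohomological degrees.

Apply the K\"unneth theorem over the principal ideal domain $\bbF_p[v_0]$, where every complex is equivalent to the sum of its cohomology groups. It shows that $H^i(G_1;Q)$ is killed by $v_0^{p-1}$ for $i>0$, and that
\[
Q^{G_1}=\bbF_p[v_0,v_1^p,v_2^p,\dots]=\bigoplus_{e=0}^{p-1}v_0^e\cdot\{y^p:y\in Q\}.
\]
So the edge map $H^s(G/G_1;Q^{G_1})\to H$ has image $\bbF_p[v_0]\cdot\phi(H)$. By the Hochschild--Serre spectral sequence, its cokernel has a filtration with $s$ layers, each killed by $v_0^{p-1}$.
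\end{proof}

\begin{lemma}\label{lem:b}
For $s\geq1$ we have $b_s(X)\leq\sum_{p^k\leq X}sp^{k+1}a_{s-1}(X/p^k)$.
\end{lemma}
\begin{proof}
Let $H_{\leq X}$ be the part of $H=H^s(G;Q)$ in degrees at most $X$. It is an $\bbF_p[v_0]$-module, since $|v_0|=0$. As $H$ lies in positive degrees, Lemma \ref{lem:frob} shows that $v_0^{s(p^k-1)}$ kills $H_{\leq X}$ once $p^k>X$. So $H_{\leq X}$ is a sum of finite cyclic modules. The number of summands is the dimension of the kernel of $v_0$. This kernel is a quotient of $H^{s-1}(G;Q/v_0)$, so there are at most $a_{s-1}(X)$ summands.

Let $r_j$ be the number of summands of length greater than $j$. Then $b_s(X)=\sum_{j\geq0}r_j$, and $r_j$ is the minimal number of generators of $v_0^jH_{\leq X}$. If $j\geq s(p^k-1)$, then this module lies in the one generated by $\phi^k(H_{\leq X/p^k})$. Since $\bbF_p[v_0]$ is a principal ideal domain, $r_j\leq a_{s-1}(X/p^k)$. Now sum over the intervals $s(p^k-1)\leq j<s(p^{k+1}-1)$.
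\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
We have $a_0(X)=O(X)$. By induction on $s$, Lemma \ref{lem:b} gives $b_s(X)=O(X\log^sX)$, and then Lemma \ref{lem:a} gives $a_s(X)=O(X\log^sX)$.
\end{proof}

\section{The density theorem}

Put $\omega=c_1|v_1|$, which depends only on $p$. Fix $h\geq2$, and let $\Omega$ be a common multiple of $c_1|v_1|,\dots,c_h|v_h|$. For large $X$, define $\nu$ and $q$ by
\[
\Omega p^\nu\leq X<\Omega p^{\nu+1},\qquad q=p^\nu .
\]
Let $\mathcal G_u\subset H^{0,u}(BP_*\mathcal N_h)$ be the $\bbF_p$-span of those monomials of Theorem \ref{thm:greek} that have degree $u$ and satisfy $j_1,\dots,j_{h-1}\leq q$. Distinct monomials are linearly independent. Implied constants may depend on $p$ and $h$.

\begin{lemma}\label{lem:many}
There is a $\gamma>0$ such that $\dim\mathcal G_u\geq\gamma(\log X)^{h-1}$ for all but $O(X^{1-\gamma})$ of the positive multiples $u\leq X$ of $\omega$.
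\end{lemma}
\begin{proof}
Choose $B$ with $p^B\geq\Omega$. For $N\leq\nu$, let $r_N\in[0,\Omega p^N)$ be the residue of $-u$ modulo $\Omega p^N$. Call $N$ \emph{good} if
\[
\Omega p^{N-B-1}\leq r_N<\Omega p^{N-B}.
\]
For good $N$ we have $0<r_N\leq p^N$, and $r_N$ increases strictly with $N$.

Given good indices $n_1<\dots<n_{h-1}$, define $j_1,\dots,j_h$ by
\[
j_1|v_1|=r_{n_1},\qquad j_i|v_i|=r_{n_i}-r_{n_{i-1}}\quad(1<i<h),\qquad j_h|v_h|=u+r_{n_{h-1}}.
\]
The first right-hand side is divisible by $\omega$. For $i>1$ the $i$th is divisible by $\Omega p^{n_{i-1}}$, and $j_{i-1}\leq r_{n_{i-1}}\leq p^{n_{i-1}}$. So \eqref{eq:admissible} holds with $N_1=0$ and $N_i=n_{i-1}$. The resulting monomial has degree $u$, and it determines the $n_i$. Thus if $g$ indices are good, then $\dim\mathcal G_u\geq\binom g{h-1}$.

Let $u$ range uniformly over the multiples of $\omega$ modulo $\Omega p^\nu$. Since $\omega$ divides $\Omega$, the first $\nu$ base $p$ digits of $r_\nu/(\Omega p^\nu)$ are independent and uniform. An index $N\geq B+1$ is good exactly when the digits in positions $\nu-N+1,\dots,\nu-N+B$ vanish and the next digit does not. As $N$ runs over the positive multiples of $B+1$, these events are independent, each of probability at least $p^{-B-1}$.

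By Chernoff's inequality, $g$ exceeds a fixed positive multiple of $\nu$ outside a set of exponentially small probability in $\nu$. The interval $[1,X]$ is covered by $p$ periods, and the lemma follows.
\end{proof}

By Theorem \ref{thm:greek}, $\delta$ sends $\mathcal G_u$ to permanent cycles. For $u>h$, let $k_u$ be the dimension of the kernel of the resulting map $\mathcal G_u\to E_\infty^{h,u}$ to the Adams--Novikov $E_\infty$-term of the sphere.

\begin{lemma}\label{lem:few}
We have $\sum_{h<u\leq X}k_u=O(X\log^{h-2}X)$.
\end{lemma}
\begin{proof}
For $s\geq1$ and $t>0$ the group $H^{s,t}(BP_*)$ is finite, and its elements of order $p$ come from $H^{s-1,t}(BP_*/p)$. Hence
\begin{equation}\label{eq:rank}
\operatorname{rank}H^{s,t}(BP_*)\leq\dim H^{s-1,t}(BP_*/p).
\end{equation}

We first bound the kernel of $\delta$. For $i\geq1$, let $\mathfrak a_i$ be the invariant ideal $(p,v_1^q,\dots,v_{i-1}^q)$, and let $\mathfrak a_0=0$. Division by $p\,v_1^q\cdots v_{h-1}^q$ embeds $BP_*/\mathfrak a_h$ in $BP_*\mathcal N_h$, and the image contains $\mathcal G_u$. On this subcomodule, $\delta$ is the composite of the connecting maps
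\[
H^{h-1-i}(BP_*/\mathfrak a_{i+1})\to H^{h-i}(BP_*/\mathfrak a_i),\qquad i=h-1,\dots,0.
\]
The kernel of the $i$th map is the image of $H^{h-1-i}(BP_*/\mathfrak a_i)$.

For $i\geq1$, the long exact sequences for $v_1^q,\dots,v_{i-1}^q$ bound the dimension of this group by a sum of $2^{i-1}$ dimensions of groups $H^s(BP_*/p)$ with $s\leq h-2$. For $i=0$ we get a bound of the same kind from \eqref{eq:rank}. Thus the kernel of $\delta$ on $\mathcal G_u$ has dimension at most a sum of boundedly many terms
\[
\dim H^{s,u+\sigma}(BP_*/p),\qquad s\leq h-2,
\]
where the shifts $\sigma$ are $O(X)$ and independent of $u$.

It remains to account for Adams--Novikov differentials. Those landing in bidegree $(h,u)$ start in subquotients of $H^{h-r,u-r+1}(BP_*)$ with $2\leq r\leq h$. The group with $r=h$ vanishes. So by \eqref{eq:rank}, the subgroup of boundaries has rank bounded by a sum of the same kind. Now sum over $u$ and apply Proposition \ref{prop:ext}.
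\end{proof}

\begin{theorem}\label{thm:density}
Fix $A>0$. For all but $O(X/\log X)$ of the integers $d\leq X$, the $p$-primary part of $\coker J_d$ has rank greater than $(\log d)^A$.
\end{theorem}
\begin{proof}
It suffices to treat one residue class of $d$ modulo $\omega$. Choose $h>A+1$ so that $u=d+h$ is divisible by $\omega$ on this class. By Lemma \ref{lem:few} and Markov's inequality,
\[
k_u\leq\tfrac12\gamma(\log X)^{h-1}
\]
for all but $O(X/\log X)$ values $u\leq X$. Together with Lemma \ref{lem:many}, this shows that $E_\infty^{h,u}$ has rank at least $\frac12\gamma(\log X)^{h-1}$, again with $O(X/\log X)$ exceptions.

This group is a subquotient of the finite group $\pi_d\bbS$, and the image of $J$ is cyclic. So $\coker J_d$ has rank at least $\frac12\gamma(\log X)^{h-1}-1$, which exceeds $(\log X)^A$ when $X$ is large.
\end{proof}

\end{document}
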